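\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Cfin}{\mathcal{C}^\dagger}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gate}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tip}{Tip}

\title{Quasi-isometries of fine curve graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

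\begin{abstract}
The homeomorphism group of a surface acts on a hyperbolic graph, the fine curve graph of Bowden, Hensel and Webb. By work of Long, Margalit, Pham, Verberne and Yao, and of Le Roux and Wolff, this graph and some of its variants have no other automorphisms. We prove the large scale version of these results: every quasi-isometry between the fine curve graphs of two closed orientable surfaces of genus at least~$2$ lies at bounded distance from a unique homeomorphism. This is the analogue for fine graphs of the theorem of Rafi and Schleimer.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and results}

Let $S$ be a closed, connected, orientable surface of genus $g\geqslant 2$. Its \emph{fine curve graph} $\Cfin(S)$ has one vertex for each essential simple closed curve, and its edges join disjoint curves. We write $d^\dagger$ for its metric. Bowden, Hensel and Webb~\cite{BHW} showed that it is hyperbolic, and used it to build quasi-morphisms on $\Homeo_0(S)$.

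The classical curve complex $\cC(S)$ is rigid in two senses. Its automorphisms are mapping classes, by Ivanov~\cite{Iva}, and so are its quasi-isometries, up to bounded distance, by Rafi and Schleimer~\cite{RS}. The first statement now has many fine versions. Long, Margalit, Pham, Verberne and Yao~\cite{LMPVY} identified the automorphism group of $\Cfin(S)$ with $\Homeo(S)$. Le Roux and Wolff~\cite{LRW} treated a nonseparating variant on general surfaces, as well as a smooth variant, and further variants appear in~\cite{BMS,BNV}. Each of these proofs depends on the exact definition of the edges. Le Roux and Wolff pointed out in~\cite[Section~1.4]{LRW} that a fine analogue of the Rafi--Schleimer theorem would unify such results, and judged it to be out of reach.

The large scale geometry of $\Cfin(S)$ has since been studied in several directions. Points of its boundary are described in~\cite{BHW2}, the connectedness of this boundary and a bounded geodesic image theorem are proved in~\cite{LT}, axes are studied in~\cite{HL}, and flats in subgraphs in~\cite{DS}. To our knowledge, its quasi-isometries had not been determined. This is what we do here.

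\begin{theorem}\label{thm:main}
Let $S$ and $S'$ be closed, connected, orientable surfaces of genus at least~$2$, and let $\phi\colon\Cfin(S)\to\Cfin(S')$ be a quasi-isometry. Then there exists a unique homeomorphism $h\colon S\to S'$ such that
\[ \sup_{a}\ d^\dagger\big(\phi(a),h(a)\big)<\infty. \]
\end{theorem}

Thus the quasi-isometry type of $\Cfin(S)$ determines $S$, and the quasi-isometry group of $\Cfin(S)$ is $\Homeo(S)$. The unification expected in~\cite{LRW} follows.

\begin{corollary}\label{cor:aut}
Let $\mathcal X$ be a connected graph whose vertices are essential simple closed curves on $S$, and whose sets of vertices and of edges are invariant under $\Homeo(S)$. If the inclusion of its vertices is a quasi-isometry to $\Cfin(S)$, then $\mathrm{Aut}(\mathcal X)=\Homeo(S)$.
\end{corollary}

\subsection{Idea of the proof of Theorem~\ref{thm:main}}

Let $G(S)$ be the group of piecewise linear homeomorphisms of $S$, with the fragmentation metric (see~\cite{Mil,MR} and Section~\ref{ssec:notation}). It maps to $\Cfin(S)$ by an orbit map $y\mapsto\dot y$, and to the extended mapping class group $\Mod^\pm(S)$ by $y\mapsto\bar y$. Most of our work goes into the next statement.

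\begin{proposition}\label{prop:main}
Let $\phi$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item There is a quasi-isometry $\Phi\colon G(S)\to G(S')$ which lifts $\phi$, up to a bounded error.
\item There is a homeomorphism $f\colon S\to S'$ such that the mapping classes of $\Phi(y)$ and of $fyf^{-1}$ differ by a fixed left translation, up to a bounded error.
\end{enumerate}
\end{proposition}

For the first point we follow the strategy of Rafi and Schleimer. They then conclude by the quasi-isometric rigidity of mapping class groups~\cite{BKMM,Ham}, whose proof rests on flats of maximal dimension. In $G(S)$ there are no such flats, since one can twist independently along any number of parallel curves.

We use the homology of the curve complex instead. A cycle of $\cC(S)$, realized by actual curves, gives a cycle of large Dehn twists surrounding a point of $G(S)$. Conversely, a cycle which surrounds a point of $G(S)$ has a \emph{charge} there, which is a homology class of $\cC(S)$. We show that the image of a cycle of twists under $\Phi$ can be deformed into a sum of such cycles. It follows that $\Phi$ acts on the homology of $\cC(S)$. This homology is blind to homeomorphisms isotopic to the identity, but it sees mapping classes, and this gives the second point.

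It remains to find the points of the surface. We use pseudo-Anosov maps of the complement of a curve $a$ to turn the bounded errors of $\Phi$ into exact information. This produces a continuum which deserves to be called the image of $a$. Finally we prove, in the spirit of~\cite{LRW}, that this correspondence between continua comes from a homeomorphism.

\subsection{Further comments}

Our proof does not cover the torus, for which the results we quote on $\cC(S)$ and $\Mod^\pm(S)$ fail, nor nonorientable surfaces. Neither do we classify all quasi-isometries of $\Homeo(S)$: the proof of Proposition~\ref{prop:main}(2) uses that $\Phi$ comes from the graph.

Several of our tools are fine versions of classical ones. The gates of Section~\ref{ssec:gates} imitate the projections to strata of flip graphs~\cite{DP}. Lemma~\ref{lem:pure} plays the role of Behrstock's inequality~\cite{Beh}. The proof of Proposition~\ref{prop:contractible} is modelled on Hatcher's flow~\cite{Hat}, and that of Lemma~\ref{lem:sides} on Handel's global shadowing~\cite{Han}. The plan of first showing that a fibration is preserved, and then exploiting it, is that of Mosher and Whyte for once-punctured surfaces, see~\cite{Mos}.

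\subsection{Organization of the article}

Section~\ref{sec:markings} develops the geometry of $G(S)$. The two parts of Proposition~\ref{prop:main} are proved in Sections~\ref{sec:lift} and~\ref{sec:mcg}. Section~\ref{sec:final} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:aut}.

\section{Markings, gates and long arcs}\label{sec:markings}

\subsection{Standard facts and notation}\label{ssec:notation}

We fix an orientation and a hyperbolic metric on $S=\HH/\Gamma$. A compact set \emph{fills} if it meets every essential simple closed curve. We fix two nonseparating simple closed geodesics $a_0,a_1$ whose union $\mu$ fills, and a piecewise linear (PL) structure for which they are PL.

Unless otherwise stated, paths, graphs and subsurfaces are PL, \emph{arcs} are embedded, and \emph{curves} are essential PL circles. These curves span an isometrically embedded, $1$-dense subgraph of $\Cfin(S)$, with which we work. A \emph{thin} neighborhood is a regular neighborhood which is small enough with respect to the finitely many objects under discussion. When needed, we achieve general position by equally small perturbations.

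The elements of $G=G(S)$ will be called \emph{markings}. For a marking $y$ we set $\dot y=y(a_0)$ and $\mu_y=y(\mu)$. We denote by $d_y$ the image of the metric of $\HH$ under a lift of $y$.

Choose a closed disk $D_0$ disjoint from $\mu$. Choose also a finite symmetric set $\Sigma\subset G$ which generates $\Mod^\pm(S)$, and such that the interiors of the disks $s(D_0)$, $s\in\Sigma$, cover $S$.

\begin{fact}[Militon]\label{fact:militon}
The set $\Sigma$ and the elements supported in $D_0$ generate $G$. For the corresponding left invariant word metric $d$, a subset of $G$ is bounded if and only if the lifts of its elements send a fixed compact fundamental domain to sets of bounded diameter.
\end{fact}

Indeed, a bound on this diameter leaves finitely many mapping classes, and on $\Homeo_0(S)$ the diameter is comparable to the fragmentation length~\cite[Section~2]{Mil}. To pass to $G$, approximate the factors of a fragmentation by PL maps. The error is a PL map close to the identity. By the PL Schoenflies theorem, it is a product of three PL maps, supported near the handles of index $0$, $1$ and $2$ of a fixed fine handle decomposition.

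\medskip

To avoid long lists of constants, in Sections~\ref{sec:markings}--\ref{sec:mcg} we work in an ultrapower over $\mathbb N$. Markings, arcs, curves, and so on, are thus internal objects, unless they are called standard. The word \emph{finite} always means bounded by a standard integer. The notations $O(r)$, $o(r)$ and $\asymp r$ refer to ratios which are finite, infinitesimal, and finite but not infinitesimal. Simplicial complexes, chains and homotopies are the ordinary ones, although their vertices may be internal objects. Besides transfer, we use two principles.
\begin{itemize}
\item \emph{Overspill:} an internal set of positive integers containing all the finite ones contains an infinite one, and vice versa. Hence an internal function with finite values is uniformly bounded.
\item \emph{Saturation:} a countable cover of an internal set by internal sets has a finite subcover.
\end{itemize}
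We write $x\approx y$ when $d(x,y)$ is finite. In this case $d_x$ and $d_y$ are quasi-isometric, with finite constants.

\subsection{Bounded webs}

A path is \emph{bounded at} $y$ if its lifts have finite $d_y$-diameter. A circle is bounded if the loop parametrizing it is, and a finite graph is bounded if its edges are. An arc contained in a disk with bounded boundary is bounded.

A \emph{web} is an internal family of paths, with polyhedral union, any two of which are connected by a finite chain of intersecting members. It is bounded at $y$ if all its members are. Lifting the members along a spanning tree of finite depth, we get a compact connected set $W\subset\HH$ which projects onto their union. It has finite $d_y$-diameter whenever the web is bounded at $y$.

\begin{lemma}\label{lem:web}
Let $A$ be a web which is bounded at $y$.
\begin{enumerate}
\item The boundary circles of a thin neighborhood $N$ of $A$ are bounded at $y$.
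\item If $A$ fills and is also bounded at $y'$, then $y\approx y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $W$ slightly so that it projects onto $N$, and let $\rho$ be a finite bound for its diameter. Suppose that an arc $\beta\subset\partial N$ is unbounded. A lift of $\beta$ meets infinitely many translates of $W$, so infinitely many lifts of $\beta$ meet $W$. These lifts are disjoint, and each contains an arc crossing the round annulus of radii $2\rho$ and $6\rho$ about a point of $W$. Each of these arcs meets the circle of radius $4\rho$ at a point of some translate of $W$. This translate stays in the annulus. It crosses none of the arcs, as they lie in the boundary of the preimage of $N$, so it touches at most two of them. Hence infinitely many translates of $W$ meet the circle, which is absurd.

If $A$ fills, its complementary disks are bounded at $y$ and $y'$, by the first point. Adding lifts of these disks to $W$, we get a connected set which projects onto $S$ and has finite diameter for both metrics. A connected fundamental domain of finite $d_y$-diameter is covered by finitely many translates of this set, so it has finite $d_{y'}$-diameter. We conclude by Fact~\ref{fact:militon}.
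\end{proof}

\subsection{Gates}\label{ssec:gates}

The \emph{pieces} of a finite graph $\nu$ cut by a set $k$ are the subarcs of edges of $\nu$ whose interiors miss $k$.

\begin{observation}\label{obs:graph}
Let $k$ and $\nu$ be finite graphs, and suppose that $\nu$ fills. Then $k\cup\nu$ contains a filling graph $\nu'\supset k$, whose number of edges is bounded in terms of those of $k$ and $\nu$. There is a marking $y$ such that $y^{-1}(\nu')$ and $y^{-1}(k)$ are standard, and at which all the pieces of $\nu$ cut by $k$ are bounded. If $k$ and $\nu$ are bounded at $x$, then $y\approx x$.
\end{observation}

\begin{proof}
Start with $k$ and the vertices of $\nu$. Add maximal pieces one at a time, as long as this can lower the number of components or enlarge the image in $H_1(S;\Z/2)$. The process stops after a bounded number of steps. One component of the resulting graph $\nu'$ then carries all the homology, so it fills. Up to $G$, there are finitely many filling graphs with a given number of edges, and this gives $y$. Every piece lies in $\nu'$ or has its interior in a complementary region, so it is bounded at $y$. The last assertion is Lemma~\ref{lem:web}(2).
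\end{proof}

\begin{lemma}\label{lem:gate}
There are a standard $L\geqslant1$ and, for every arc or curve $k$, an $L$-Lipschitz map $\gate_k\colon G\to G$ with the following properties.
\begin{enumerate}
\item[(a)] The set $k$ is bounded at $\gate_k(y)$. So is every arc or curve which is bounded at $y$ and whose interior misses $k$.
\item[(b)] If $k$ and the pieces of $\mu_y$ cut by $k$ are bounded at $y'$, then $y'\approx\gate_k(y)$.
\end{enumerate}
In particular, if $k$ is bounded at $y'$, then $\gate_k(y')\approx y'$, and for all $y$,
\begin{equation}\label{eq:gate}
d(y,\gate_k(y))\leqslant 2L\,d(y,y')+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gate_k(y)$ be the marking given by Observation~\ref{obs:graph} for $\nu=\mu_y$, the standard graphs being chosen in a fixed finite list. Property~(b) follows from Lemma~\ref{lem:web}(2).

If $s$ is a generator, then $\mu_y\cup\mu_{ys}$ is a finite graph. Applied to $k$ and this graph, the observation gives a marking which, by~(b), is at finite distance from both $\gate_k(y)$ and $\gate_k(ys)$. So $d(\gate_k(y),\gate_k(ys))$ is always finite, hence uniformly bounded.

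Finally let $e$ be bounded at $y$, with interior disjoint from $k$. Then $y'=\gate_e(y)\approx y$, and $e\cup\mu_{y'}$ is a finite graph. Applied to $k$ and this graph, the observation gives a marking at which $e$ is bounded. By~(b) it is at finite distance from $\gate_k(y')$, hence from $\gate_k(y)$.
\end{proof}

Note that if $k$ is a curve and $z=\gate_k(y)$, then $d^\dagger(k,\dot z)$ is uniformly bounded.

\subsection{Unbounded arcs}

In this paragraph we fix a marking $x$. Bounded means bounded at $x$, unless another marking is named.

A \emph{domain} is a compact connected subsurface whose boundary circles are essential and bounded. Annuli and $S$ itself are allowed. The complexity of a domain is three times its genus plus its number of boundary curves. It decreases when we pass to a nonisotopic subdomain. An unbounded arc $e$ is \emph{pure} in the domain $Y$ if it lies in the interior of $Y$, and no unbounded subarc of $e$ lies in a domain of smaller complexity. Every unbounded arc contains a pure one.

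We will use the following \emph{cutting remark}. Let $e$ be pure in $Y$. Let $A$ be a finite union of bounded webs, each of which contains a curve, and let $e_1\subset e$ be an unbounded arc missing $A$. Remove from $Y$ a thin neighborhood of $A\cup\partial Y$, and let $Y'$ be the component containing $e_1$. Its boundary is bounded, by Lemma~\ref{lem:web}. An inessential boundary circle would bound a disk containing $e_1$, which is impossible. So $Y'$ is a domain, and by purity it is isotopic to $Y$.

In particular, $Y$ can be isotoped into any domain which contains an unbounded subarc of $e$. So $e$ determines the isotopy class of $Y$, and its unbounded subarcs determine the same class. For each class of domains other than $S$, choose the class of one boundary curve, and call it the \emph{label} of the corresponding pure arcs. If $Y=S$, the label is a symbol $\star$. Two labels are \emph{compatible} if they are equal, or adjacent in $\cC(S)$.

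\begin{lemma}\label{lem:pure}
Let $e,e'$ be disjoint unbounded arcs, with $e$ pure in $Y$. Then some unbounded subarc of $e'$ either lies in $Y$, or misses a domain $Y'\subset Y$ isotopic to $Y$. If $e'$ is pure, the labels of $e$ and $e'$ are compatible.
\end{lemma}

\begin{proof}
Suppose that all the components of $e'\cap Y$ are bounded. Shorten $e'$ so that its endpoints lie outside $Y$. The cutting remark, with $A=\partial Y\cup(e'\cap Y)$, gives $Y'$.

Now let $e'$ be pure in $Z$. In the case just treated, the cutting remark for $e'$ and $A=\partial Y'$ gives a domain isotopic to $Z$ and disjoint from $Y'$. The same holds with the roles of $e$ and $e'$ exchanged. In the remaining case, each of $Y$ and $Z$ can be isotoped into the other, so they are isotopic.
\end{proof}

\begin{lemma}\label{lem:dominant}
There is a standard $\eps_0>0$ with the following property. Let $y\not\approx x$, and let $\nu$ be a finite filling graph, bounded at $y$. Then $\nu$ contains a pure arc whose label is compatible with the label of every pure arc that is bounded at some marking within $\eps_0\,d(x,y)$ of $y$.
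\end{lemma}

We call such an arc, and its label, \emph{dominant} for $y$.

\begin{proof}
By Lemma~\ref{lem:web}(2), $\nu$ contains pure arcs. Any two of them have disjoint unbounded subarcs, so their labels $\alpha_1,\dots,\alpha_m$ are pairwise compatible, and $m\leqslant 3g-3$. Suppose that each $\alpha_i$ is incompatible with the label of a pure arc $e_i$, which is bounded at a marking within $\eps_0\,d(x,y)$ of $y$.

Let $k_i(r)$ be an initial subarc of $e_i$ whose lifts have $d_x$-diameter $r$. For $r$ finite, put $y'=\gate_{k_m(r)}\circ\dots\circ\gate_{k_1(r)}(y)$. By~\eqref{eq:gate},
\[ d(y,y')\leqslant 2mL^m\eps_0\,d(x,y)+O(1). \]
We take $\eps_0=1/(12gL^{3g})$, so that $y'\not\approx x$. The pieces of $\nu$ cut by all the $k_i(r)$, and the pieces of each $k_i(r)$ cut by the later ones, are bounded at $y'$. They contain a filling web, so one of them is unbounded at $x$, and this must be a piece of $\nu$.

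Thus, for every finite $r$, some arc of $\nu$ misses all the $k_i(r)$ and has lifts of $d_x$-diameter at least $r$. By overspill this holds for an infinite $r$. We get a pure arc of $\nu$ which misses an unbounded subarc of every $e_i$. Its label is one of the $\alpha_i$, and this contradicts Lemma~\ref{lem:pure}.
\end{proof}

\section{From curves to markings}\label{sec:lift}

\subsection{Comparing markings through their gates}

Let $n_0=d^\dagger(a_0,a_1)$.

\begin{lemma}\label{lem:detect}
Suppose that $d^\dagger(\dot y,\dot y')\leqslant n$, with $n$ finite, and that $\gate_c(y)\approx\gate_c(y')$ for every curve $c$ within $n+n_0$ of $\dot y$. Then $y\approx y'$.
\end{lemma}

\begin{proof}
Here bounded means bounded at $y$. If $y\not\approx y'$, one of the two curves of $\mu_{y'}$ is unbounded. Call it $b_0$, and choose a path $b_0,\dots,b_N=\dot y$ with $N\leqslant n+n_0$. Let $b_j$ be its first bounded vertex. We claim that for each $i<j$ there is a bounded curve $c_i$, within $N-i$ of $\dot y$, which misses an unbounded arc of $b_i$.

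We can take $c_{j-1}=b_j$. Given $c_i$, the cutting remark gives an arc of $b_i$ which is pure in a domain $Y$ disjoint from $c_i$. Apply Lemma~\ref{lem:pure} to this arc and an unbounded arc of $b_{i-1}$. It shows that either $c_i$ or a boundary curve of $Y'$ can serve as $c_{i-1}$. This proves the claim.

The arc of $b_0$ which misses $c_0$ is bounded at $\gate_{c_0}(y')\approx\gate_{c_0}(y)\approx y$, a contradiction.
\end{proof}

If $d^\dagger(b,c)\geqslant3$, then $b\cup c$ fills. We then write $\gate_c(b)$ for $\gate_c(y)$, where $y$ is any marking at which $b$ is bounded. Up to finite distance, this is the only marking at which $c$ and the pieces of $b$ cut by $c$ are bounded. Two disjoint curves are bounded at a common marking, so we get the following.

\begin{observation}\label{obs:far}
If $b$ and $b'$ are joined by a finite path which stays at distance at least $3$ from $c$, then $\gate_c(b)\approx\gate_c(b')$.
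\end{observation}

\subsection{Proof of Proposition~\ref{prop:main}(1)}

We need two known results. A \emph{bicorn} of two transverse curves is a curve formed by one arc of each.

\begin{fact}[{\cite{Ras}, see \cite[Section~2.1]{BHW2} and \cite[Section~4]{HL}}]\label{fact:bicorn}
Every vertex of a geodesic of $\Cfin(S)$ between two transverse nonseparating curves lies at uniformly bounded distance from one of their bicorns.
\end{fact}

\begin{fact}[{\cite[Theorem~1.1]{Wri}}]\label{fact:wright}
The complement of every ball of $\cC(S)$ is connected.
\end{fact}

The map $\Cfin(S)\to\cC(S)$ is $1$-Lipschitz, paths lift, and its fibers are connected. By lifting a long geodesic of $\cC(S)$ and using Fact~\ref{fact:wright}, we find, for every standard $r$, standard nonseparating curves $u,v$ such that:
\begin{itemize}
\item the distance from $a_0$ to a geodesic from $u$ to $v$ is bounded independently of $r$;
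\item the curves $u$, $v$ and $s(u)$, $s\in\Sigma$, are joined by paths outside the ball $B(a_0,r)$.
\end{itemize}
Applying a homeomorphism supported in a disk off $a_0$, we may also suppose that $u$ misses $D_0$. The second property then holds for every generator $s$, with paths of bounded length.

We may suppose that the values of $\phi$ are nonseparating PL curves. Given $y$, let $u'=\phi(y(u))$ and $v'=\phi(y(v))$, made transverse. By the Morse lemma and Fact~\ref{fact:bicorn}, they have a bicorn $b$ whose distance to $\phi(\dot y)$ is bounded independently of $y$ and $r$. For $r$ large, we set
\[ \Phi(y)=\gate_b(u'). \]
This map lifts $\phi$, with an error independent of $r$.

Let $s$ be a generator. We check that $\Phi(y)\approx\Phi(ys)$ by means of Lemma~\ref{lem:detect}. The curves $c$ to be tested lie at a distance from $\phi(\dot y)$ which is bounded independently of $r$. If $r$ is large enough, Observation~\ref{obs:far} gives
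\[ \gate_c(u')\approx\gate_c(v')\approx\gate_c\big(\phi(ys(u))\big). \]
Consider $c$, the pieces of $b$ cut by $c$, and the pieces of $u'$ cut by $b\cup c$. They form a filling web which is bounded at $\gate_c(\Phi(y))$. Since $b$ is a bicorn, this web is also bounded at $\gate_c(u')\approx\gate_c(v')$. Hence $\gate_c(\Phi(y))\approx\gate_c(u')$. The same argument applies to $ys$, so $\gate_c(\Phi(y))\approx\gate_c(\Phi(ys))$. Thus $\Phi(y)\approx\Phi(ys)$, and $\Phi$ is Lipschitz.

In the same way, a quasi-inverse of $\phi$ has a Lipschitz lift $\Psi$. Then $\Theta=\Psi\circ\Phi$ is a Lipschitz lift of the identity. Fix a standard $f\in G$ with $\dot f$ very far from $a_0$. For $c$ in a fixed neighborhood of $\dot y$, we have
\[ \gate_c(\Theta(y))\approx\gate_c(\Theta(yf))\approx\gate_c(yf)\approx\gate_c(y), \]
where the middle relation is Observation~\ref{obs:far}. By Lemma~\ref{lem:detect}, $\Theta(y)\approx y$ for all $y$. The same holds for $\Phi\circ\Psi$, so $\Phi$ is a quasi-isometry. \qed

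\section{Recognizing the mapping class group}\label{sec:mcg}

\subsection{Cycles of twists and their charges}

Fix an integer $n\geqslant1$. All cycles will have degree $n$. We denote by $H(S)$ the standard group $H_n(\cC(S);\Z)$, and by $H(S)^*$ its ultrapower. By Harer~\cite{Har2}, $H(S)$ is nonzero exactly when $n=2g-2$.

For a marking $x$ and a standard $\eps>0$, we define a simplicial complex $\cL_\eps(x)$. Its vertices are the markings at infinite distance from $x$. A finite set $E$ of vertices is a simplex if $\operatorname{diam}E\leqslant\eps\,d(x,E)$. We put $\cL(x)=\cL_{\eps_0}(x)$. By Lemma~\ref{lem:dominant}, choosing a dominant label for each vertex gives a simplicial map from $\cL(x)$ to the disjoint union of the curve complex and the point $\star$. It induces a homomorphism
\[ \kappa_x\colon H_n(\cL(x))\longrightarrow H(S)^*, \]
which we call the \emph{charge} at $x$.

A map from a finite polyhedron to $G$ is \emph{$\eps$-continuous around $x$} if every point has a neighborhood whose image $E$ satisfies $\operatorname{diam}E\leqslant\eps\,d(x,E)$, with $d(x,E)$ infinite. On any fine enough triangulation, it defines a simplicial map to $\cL_\eps(x)$. So it sends cycles to well defined homology classes.

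A \emph{twist} is a closed essential annulus together with an element $\tau\in G$, supported in it, which represents the positive Dehn twist. It is bounded at $y$ if the boundary of the annulus is bounded at $y$ and $\tau y\approx y$. Let $\cT$ be the complex whose simplices are the finite sets of twists with disjoint annuli. Given a collar $c\times[0,1]$ of a curve $c$, a \emph{thin twist along $c$} is obtained by rescaling a fixed model twist to $c\times[\eta,2\eta]$, with $\eta$ small.

The fine curve complex maps to $\cC(S)$ by a homotopy equivalence~\cite[Theorem~1.1]{DHNS}. In a finite subcomplex, we can replace curves by PL approximations, and these by thin twists. Every twist is also disjoint from a thin twist along the boundary of its annulus. Hence \emph{the homology of the complex of standard twists is $H(S)$}. We write $[v]\in H(S)^*$ for the class of a cycle $v$ of $\cT$.

\begin{lemma}\label{lem:thin}
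Let $x,y$ be markings, and let $c_1,\dots,c_m$ be disjoint curves bounded at $y$. There is a finite filling graph $\nu$, bounded at $y$, such that all thin enough twists $\tau_i$ along the $c_i$ have the following properties.
\begin{enumerate}
\item They are bounded at $y$, and their annuli meet $\nu$ in finitely many arcs, which are bounded at $x$.
\item For all exponents $n_i$, we have $d\big(x,\prod\tau_i^{n_i}y\big)\geqslant d(x,y)/C-O(1)$, where $C$ depends only on $m$ and $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Observation~\ref{obs:graph} gives $\nu$ containing the $c_i$. The annuli meet it in short disjoint arcs $k_1,\dots,k_p$, with $p$ bounded in terms of $m$. A twist $\tau_i$ replaces such an arc by one turn along $c_i$. So $\tau_i(\nu)$ is bounded at both $y$ and $\tau_iy$, and $\tau_iy\approx y$.

Let $\gate=\gate_{k_p}\circ\dots\circ\gate_{k_1}$. Then $\gate(x)\approx x$. The part of $\nu$ outside the annuli is bounded at $y'=\prod\tau_i^{n_i}y$, so the whole of $\nu$ is bounded at $\gate(y')$, and $\gate(y')\approx y$. Hence $d(x,y)\leqslant L^pd(x,y')+O(1)$.
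\end{proof}

For a marking $x$ and an infinite integer $R$, we define a map on the realization of $\cT$ by
\[ \iota_{x,R}\Big(\sum t_i\tau_i\Big)=\prod\tau_i^{\lfloor t_iR\rfloor}\,x. \]
On a finite subcomplex whose vertices are bounded at $x$, there is a finite $C$ such that
\begin{equation}\label{eq:cone}
d(\iota_{x,R}(\xi),\iota_{x,R}(\xi'))\leqslant C(R|\xi-\xi'|+1),\qquad R/C\leqslant d(x,\iota_{x,R}(\xi))\leqslant CR.
\end{equation}
The lower bound already holds in $\Mod^\pm(S)$, where groups generated by disjoint twists are undistorted~\cite{FLM}. It depends only on the isotopy classes of the annuli.

We say that a cycle $v$ is \emph{$M$-bounded} at $x$ if $M$ bounds its number of simplices, its coefficients, and all the quantities expressing that its vertices are bounded at $x$.

\begin{lemma}\label{lem:charge}
For every standard $M$ there is a standard $\theta>0$ with the following properties. Let $v$ be $M$-bounded at $x$, let $R$ be infinite, let $Z=\iota_{x,R}(v)$, and suppose that $d(x,z)\leqslant\theta R$.
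\begin{enumerate}
\item If $z\approx x$, then $\kappa_z(Z)=[v]$. Otherwise $\kappa_z(Z)=0$.
\item If $d(x,z)\asymp R$, then $Z$ bounds a chain which is $\eps$-continuous around $z$ for all standard $\eps>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\theta=1/(2C)$, with $C$ as in~\eqref{eq:cone}, and subdivide $v$ finely.

Suppose that $z\approx x$. For each vertex $\xi=\sum t_i\tau_i$ of the subdivision, choose $i$ with $t_i>0$, and an arc $l$ bounded at $x$ which crosses the annulus of $\tau_i$. The arc $\tau_i^{\lfloor t_iR\rfloor}(l)$ is bounded at $\iota_{x,R}(\xi)$ and unbounded at $z$. So it contains a pure arc whose label is the class of this annulus. By dominance, the map which sends $\xi$ to this label is contiguous to the map defining $\kappa_z(Z)$. It sends the subdivided cycle to $[v]$.

Suppose now that $z\not\approx x$. Replace each twist of $v$ by a thin twist just outside its annulus, so that Lemma~\ref{lem:thin} applies to the pair $(z,x)$ and to every simplex. Transferring the exponents linearly from the old twists to the new ones gives a homotopy which stays at distance at least $R/C$ from $x$. So we may work with the new twists. Letting the exponents decrease linearly to $0$ then proves~(2), by Lemma~\ref{lem:thin}(2).

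For each simplex $\sigma$ of $v$, Lemmas~\ref{lem:dominant} and~\ref{lem:thin}(1) give an arc $e_\sigma$ which is dominant for $x$, as seen from $z$, and which misses the annuli of $\sigma$. This arc is bounded at every point of $\iota_{x,R}(\sigma)$. Send each vertex of the subdivision to the label of $e_\sigma$, where $\sigma$ is the smallest simplex containing it. These labels are pairwise compatible, so this map has its image in a simplex. By dominance it is contiguous to the map defining $\kappa_z(Z)$. Hence $\kappa_z(Z)=0$.
\end{proof}

The next statement says that cycles of twists account for all the cycles we will meet.

\begin{proposition}\label{prop:decomposition}
Let $R$ be infinite. Let $Z$ be the image of a cycle under a map from a finite complex to $G$ which satisfies the inequalities~\eqref{eq:cone}, and whose projection to $\Cfin(S)$ has finite diameter. Let $\eps>0$ be standard. Then there are finitely many cycles $w_i$ of $\cT$, bounded at markings $x_i$ with $d(x,x_i)=o(R)$, such that
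\[ Z-\sum_i\iota_{x_i,R}(w_i) \]
bounds a chain of $\cL_\eps(x)$ whose vertices are at distance $\asymp R$ from $x$.
\end{proposition}

Its proof occupies Sections~\ref{ssec:contractible} and~\ref{ssec:decomposition}. We first use it to complete the proof of Proposition~\ref{prop:main}.

\subsection{Proof of Proposition~\ref{prop:main}(2)}

Let $v$ be a cycle of twists bounded at $x$, and let $R$ be infinite. Put $x'=\Phi(x)$ and $Z=\Phi(\iota_{x,R}(v))$. A product of disjoint twists fixes the boundaries of their annuli, so $\iota_{x,R}(v)$ projects to a set of finite diameter in $\Cfin(S)$. Since $\Phi$ lifts $\phi$, Proposition~\ref{prop:decomposition} applies to $Z$ and $x'$. We set
\[ \ch(v,x,R)=\sum_z\kappa_z(Z)\in H(S')^*, \]
where $z$ runs over representatives of the $\approx$-classes at distance $o(R)$ from $x'$. By Proposition~\ref{prop:decomposition} and Lemma~\ref{lem:charge}, the sum is finite and equals $\sum[w_i]$.

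\begin{lemma}\label{lem:sharp}
There is a standard homomorphism $\Phi_\sharp\colon H(S)\to H(S')$ such that, for all $v,x,R$ as above,
\[ \ch(v,x,R)=\Phi_\sharp[v]\ \in\ \Phi(x)\cdot H(S'). \]
\end{lemma}

\begin{proof}
The definition of $\ch$ is not internal. The main point is that the function is nevertheless internal, once we fix a standard $M$ and an infinite $R_0$, and restrict to the triples where $v$ is $M$-bounded at $x$ and $R\geqslant R_0$.

A \emph{certificate} for such a triple consists of the following data:
\begin{itemize}
\item a standard integer $M'$ and a standard rational $\theta>0$;
\item finitely many cycles $w_i$, which are $M'$-bounded at markings $x_i\in B(x',\theta R)$;
\item a finite chain with boundary $Z-\sum\iota_{x_i,R}(w_i)$, which is a chain of $\cL(z)$ for all $z\in B(x',\theta R)$.
\end{itemize}
We require $\theta$, and the mesh of the subdivisions of $v$ and of the $w_i$, to be small enough in terms of $M$, $M'$ and $\Phi$ for the uses of Lemma~\ref{lem:charge} below. Certificates exist, by Proposition~\ref{prop:decomposition} with $\eps=\eps_0/2$.

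Take any certificate, and let $z\in B(x',\theta R)$. By Lemma~\ref{lem:charge}(1), $\kappa_z(Z)=\sum_{x_i\approx z}[w_i]$. On the other hand, if $d(x',z)\asymp R$, we can apply Lemma~\ref{lem:charge}(2) to $v$ and $\Psi(z)$, and push the chain forward by $\Phi$. This gives $\kappa_z(Z)=0$. Hence \emph{every} certificate satisfies $\sum[w_i]=\ch(v,x,R)$.

There are countably many choices for the constants and the combinatorics of a certificate. For each choice, being a certificate is an internal condition. By saturation, finitely many choices suffice for all our triples. So $\ch$ is internal.

Clearly $\ch(v,x,R+1)=\ch(v,x,R)$. By internal induction, and since $R_0$ is arbitrary, $\ch(v,x,R)$ does not depend on $R$. For every infinite $R$, this class is represented by a sum of at most $R$ simplices, whose vertices have length at most $R$ in the metric of a marking within $R$ of $x'$. By overspill the same is true for a finite $R$. So the class lies in $x'\cdot H(S')$.

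In particular, $\ch$ is standard when $v$ and $x$ are. It is then independent of $x$, additive in $v$, and zero on boundaries of standard chains. This defines $\Phi_\sharp$. For each $M$, we have obtained a standard statement: if $v$ is $M$-bounded at $x$, then for all large enough $R$ there is a certificate, of one of our finitely many types, with sum $\Phi_\sharp[v]$. By transfer, and by the independence of $R$, the formula holds for all $v$ and $x$.
\end{proof}

Now apply $\Psi$ to the chain given by Proposition~\ref{prop:decomposition}, with $\eps$ small, and add up the charges at distance $o(R)$ from $x$. We obtain
\[ [v]=\sum_i\Psi_\sharp[w_i]=\Psi_\sharp\Phi_\sharp[v]. \]
By symmetry, $\Phi_\sharp$ is an isomorphism. Taking $n=2g-2$, we see that $S$ and $S'$ have the same genus. From now on we identify them by a PL homeomorphism, and keep this value of $n$. Lemma~\ref{lem:sharp}, for $\Phi$ and for $\Psi$, gives
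\begin{equation}\label{eq:sharp}
\Phi_\sharp\big(x\cdot H(S)\big)=\Phi(x)\cdot H(S)\qquad\text{for every marking }x.
\end{equation}

\begin{lemma}\label{lem:discrete}
A mapping class which preserves the subgroup $H(S)$ of $H(S)^*$ is standard.
\end{lemma}

\begin{proof}
It suffices to find a finite subset of $H(S)$ whose pointwise stabilizer is finite. Indeed, by transfer, our mapping class agrees with a standard one on this subset.

Let $\Lambda$ be a torsion free subgroup of finite index in the orientation preserving mapping class group, and let $\Lambda_0$ be the stabilizer in $\Lambda$ of the class of $a_0$. By~\cite{Har2}, both groups are of type FP and have cohomological dimension $m=4g-5$, and $H(S)\cong H^m(\Lambda;\Z\Lambda)$. Consider the equivariant restriction map
\[ H^m(\Lambda;\Z\Lambda)\longrightarrow H^m(\Lambda_0;\Z\Lambda)=\bigoplus_{\Lambda_0\backslash\Lambda}H^m(\Lambda_0;\Z\Lambda_0). \]
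The functor $H^m(\Lambda;\cdot)$ is right exact and commutes with direct sums. So if this map were zero, restriction would vanish for all coefficient modules. This contradicts Shapiro's lemma for the module coinduced from $\Z\Lambda_0$.

Hence some class in $H(S)$ has an image with finite nonempty support in $\Lambda_0\backslash\Lambda$. Its stabilizer in $\Lambda$ preserves a finite nonempty set of vertices of $\cC(S)$. Take this class together with its image under a high power of a pseudo-Anosov element of $\Lambda$. Their common stabilizer in $\Lambda$ preserves a finite filling set of vertices, so it is finite.
\end{proof}

Suppose that $\bar x$ and $\bar y$ are at finite distance in $\Mod^\pm(S)$. Then $x\cdot H(S)=y\cdot H(S)$. By~\eqref{eq:sharp} and Lemma~\ref{lem:discrete}, the classes of $\Phi(x)$ and $\Phi(y)$ are at finite distance. Thus $\Phi$ descends to a coarsely Lipschitz map of $\Mod^\pm(S)$. The same holds for $\Psi$, so this map is a quasi-isometry. By~\cite[Theorem~1.1]{BKMM}, every quasi-isometry of $\Mod^\pm(S)$ lies at bounded distance from a left translation. \qed

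\subsection{Contractibility of some complexes of curves}\label{ssec:contractible}

Let $r\geqslant1$, and let $\Omega$ be the set of markings at distance $O(r)$ from a given one. We denote by $\cB(\Omega)$ the complex whose simplices are the finite sets of curves which are bounded at a common marking of $\Omega$. By~\eqref{eq:gate}, if $k$ is bounded at a marking of $\Omega$, then $\gate_k$ preserves $\Omega$.

\begin{proposition}\label{prop:contractible}
The components of $\cB(\Omega)$ are contractible. If $y,y'\in\Omega$ and $d^\dagger(\dot y,\dot y')$ is finite, then $\dot y$ and $\dot y'$ lie in the same component.
\end{proposition}

We will slide curves along a growing arc. This takes an infinite number of elementary steps, and the following lemma allows us to replace them by a finite number.

\begin{lemma}\label{lem:stairs}
Let $y,y'\in\Omega$, and let $O_1,\dots,O_m$ be open sets. Suppose that each $O_i$ contains an essential annulus with one boundary curve bounded at $y$ and the other bounded at $y'$. Then there is a finite sequence $y=y_0,\dots,y_N=y'$ in $\Omega$ such that, for all $i$ and $j$, some curve in $O_i$ is bounded at both $y_{j-1}$ and $y_j$.
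\end{lemma}

\begin{proof}
Let $b$ be a curve bounded at $y$, let $b'$ and $k$ be curves bounded at $y'$, and put $y''=\gate_k(y)$. We claim that if $b$ and $b'$ cobound an annulus $V$, then some curve $b''$ in the interior of $V$ is bounded at $y''$; and that if $b=b'$, then $b''=b$ is bounded at $y''$.

In the first case, take the union of $b$ and of the components of $k\cap V$ with both ends on $b$. Let $b''$ be the essential boundary curve, inside $V$, of a thin neighborhood of this union. It meets $k$ once on each arc of $k$ which crosses $V$. Between these points it follows the boundary of a thin neighborhood of $k\cup b$. So in both cases, by Lemmas~\ref{lem:gate} and~\ref{lem:web}, the pieces of $b''$ cut by $k$ are bounded at $y''$. Now lift one period of $b''$. Its cutting points lie at finite $d_{y'}$-distance from one period of a lift of $b'$. Hence they are covered by finitely many lifts of the loop $k$, and each of these has finite $d_{y''}$-diameter. The claim follows.

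Let $b,b'$ bound the given annulus in $O_1$, and insert $y''=\gate_{b'}(y)$ between $y$ and $y'$. Then $b$ is bounded at $y$ and $y''$, and $b'$ at $y''$ and $y'$. This is the conclusion for $O_1$. By the claim, for every other $O_i$, both pairs $(y,y'')$ and $(y'',y')$ inherit the hypothesis from $(y,y')$. They also inherit the conclusion if it already holds. We treat $O_2,\dots,O_m$ in turn, in the same way.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contractible}]
Let $K$ be a finite connected subcomplex. For each simplex $\sigma$, choose $y_\sigma\in\Omega$ at which it is bounded. Choose a vertex $a_*$, and a disjoint parallel curve $c$ which is bounded at $y_{a_*}$. Let $k_t$, $0<t<1$, be the initial arcs of a parametrization of $c$, and write $\gate_t=\gate_{k_t}$.

Call $\sigma$ \emph{full} at time $t$ if the union of $k_t$ and of the curves of $\sigma$ fills. In this case $\gate_t(y_{\sigma'})\approx\gate_t(y_\sigma)$ for all $\sigma'\supset\sigma$, by Lemma~\ref{lem:web}(2). The vertex $a_*$ is never full.

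For a vertex $a$ which is not full, let $A_t(a)$ be a thin neighborhood of the component of $k_t\cup a$ containing $a$, with its complementary disks added. Let $f_t(a)$ be one of its boundary curves. For a full vertex, let $f_t(a)$ be any curve bounded at $\gate_t(y_a)$. By Lemma~\ref{lem:web}, $f_t(\sigma)$ is bounded at $\gate_t(y_\sigma)$. So $f_t\colon K\to\cB(\Omega)$ is simplicial, and different choices give contiguous maps.

For $t$ close enough to $0$ we have $\gate_t(y_\sigma)\approx y_\sigma$, so $f_t$ is contiguous to the inclusion. For $t$ close enough to $1$, the curve $c$ is bounded at every $\gate_t(y_\sigma)$, so $f_t$ is contiguous to a constant. If $s<t$ are so close that $k_t\smallsetminus k_s$ is bounded at every $y_\sigma$, then $\gate_s(y_\sigma)\approx\gate_t(y_\sigma)$ by Lemma~\ref{lem:gate}, so $f_s$ and $f_t$ are contiguous. The set of full simplices and the isotopy classes of the $A_t(a)$ are internal, monotone functions of $t$, so they change finitely many times. It thus remains to show that $f_s$ and $f_t$ are homotopic when none of them changes on $[s,t]$.

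Let $K_0$ be the subcomplex of simplices which are not full. For $\sigma\in K_0$, let $O_\sigma$ be an open thin neighborhood of $k_t\cup\sigma$, with the disks bounded by its boundary circles added. We choose these sets increasing with $\sigma$, and with $O_a\supset A_t(a)\supset A_s(a)$. Let $\Delta(\sigma)$ be the subcomplex of $\cB(\Omega)$ spanned by its vertices contained in $O_\sigma$.

This subcomplex is contractible. Indeed, any finite set of its vertices misses a curve $c'\subset O_\sigma$ close to the boundary. This curve is bounded at $\gate_t(y_\sigma)$, and applying $\gate_{c'}$ shows that it is a cone point. Hence there is a homotopy $H_0$ from $f_s$ to $f_t$ on $K_0$ which is carried by $\Delta$, and any two such homotopies are homotopic relative to their ends.

Let $U$ be a component of the set of full simplices, for the face relation, and let $\overline U$ be the subcomplex it generates. Since $K$ is connected and $a_*$ is not full, $\overline U$ contains a vertex of $K_0$. Up to finite distance, $y=\gate_s(y_\sigma)$ and $y'=\gate_t(y_\sigma)$ do not depend on $\sigma\in U$. For each vertex $a$ of $\overline U\cap K_0$, the difference $A_t(a)\smallsetminus A_s(a)$ consists of annuli. So Lemma~\ref{lem:stairs} applies to the sets $O_a$, and gives $y_0,\dots,y_N$.

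Let $h_j$ send each vertex $a$ of $\overline U$ to a curve bounded at both $y_{j-1}$ and $y_j$, chosen in $O_a$ when $a\in K_0$. On $\overline U$, consecutive maps in the sequence $f_s,h_1,\dots,h_N,f_t$ are contiguous. On $\overline U\cap K_0$ the resulting homotopy is carried by $\Delta$. By the homotopy extension property, we may modify it so that it agrees there with $H_0$. The different $\overline U$ meet only in $K_0$, so these homotopies can be glued. This proves the first assertion.

For the second, let $K$ consist of the edge $\sigma=\{y(a_0),y(a_1)\}$ and of a finite path of $\Cfin(S)$ from $\dot y$ to $a_*=\dot y'$. Run the construction above in a larger set of markings, with $y_\sigma=y$ and $y_{a_*}=y'$. The edge $\sigma$ is always full. The markings $\gate_t(y)$ lie in $\Omega$, and so do those inserted between them by Lemma~\ref{lem:stairs}. We get a finite sequence from $y$ to $y'$ in $\Omega$, in which consecutive markings have a common bounded curve.
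\end{proof}

By saturation, the proposition is uniform in the following sense. Call a simplicial map \emph{$M$-controlled} at $(y,r)$ if its domain has at most $M$ simplices, and the curves of each simplex have lifts (of one period) of diameter at most $M$ at some marking within $Mr$ of $y$. For every standard $M$ there is a standard $M'$, independent of $y$ and $r$, such that:
\begin{itemize}
\item every $M$-controlled sphere of positive dimension bounds an $M'$-controlled ball;
\item if $d(y,y')\leqslant r$ and $d^\dagger(\dot y,\dot y')\leqslant M$, then $\dot y$ and $\dot y'$ are joined by an $M'$-controlled path.
\end{itemize}

\subsection{Proof of Proposition~\ref{prop:decomposition}}\label{ssec:decomposition}

We also write $Z\colon K\to G$ for the given map, and we may suppose that $K$ has dimension $n$. Let $\Omega$ be the set of markings at distance $O(R)$ from $x$. Subdivide $K$ so that the images of its simplices have diameter at most $\delta R$, where $\delta>0$ is standard and small.

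Send each vertex to the curve $\dot y$, where $y$ is its image under $Z$, and apply the uniform statement above to one skeleton after the other. We get a subdivision $K_1$ and a simplicial map $f\colon K_1\to\cB(\Omega)$. Each $f(\sigma)$ is bounded at a marking $y_\sigma$ within $M\delta R$ of $Z(\sigma)$, where $M$ does not depend on $\delta$. By Proposition~\ref{prop:contractible}, $f$ extends to a triangulation $K_2$ of the cone over $K_1$. We choose markings $y_\sigma\in\Omega$ for the new simplices as well.

Call $\sigma$ filling if the union of the curves of $f(\sigma)$ fills. In this case $y_{\sigma'}\approx y_\sigma$ for all $\sigma'\supset\sigma$, and we put $\tau_\sigma=\mathrm{id}$. Otherwise, take a thin neighborhood of this union, with thickness increasing with $\dim\sigma$, and let $\tau_\sigma$ be a thin twist along one of its essential boundary curves. Nested simplices have disjoint twists, and $\tau_\sigma$ is bounded at $y_{\sigma'}$ for all $\sigma'\supset\sigma$.

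In the barycentric subdivision of $K_2$, write a point as $\xi=\sum t_i\sigma_i$, with $\sigma_0\subset\dots\subset\sigma_p$ and all $t_i>0$. Let $s(\xi)$ be the total weight of the $\sigma_i$ which are not filling. For $0\leqslant T=O(R)$, set
\[ y(\xi)=y_{\sigma_p},\qquad Z_T(\xi)=\prod_i\tau_{\sigma_i}^{\lfloor t_iT\rfloor}\,y(\xi). \]
If the twists are thin enough, Lemma~\ref{lem:thin} and the undistortion of twists give
\begin{align}
d(x,Z_T(\xi))&\geqslant d(x,y(\xi))/C_1-O(1),\label{eq:low1}\\
d(x,Z_T(\xi))&\geqslant s(\xi)T/C_2-C_2R.\label{eq:low2}
\end{align}
Here $C_1$ and $C_2$ are finite and independent of $T$, and $C_1$ is also independent of $\delta$. At scale $R$, the only discontinuities of $Z_T$ come from the jumps of $y(\xi)$, and they have the same size as these jumps. The jumps are $O(R)$ everywhere, at most $3M\delta R$ on $K_1$, and finite where $s<1$.

Choose $\delta$ small. By~\eqref{eq:low1}, for every standard $N$, the family $(Z_T)_{0\leqslant T\leqslant NR}$ is a homotopy on $K_1$ which is $\eps$-continuous around $x$. It starts from a map contiguous to $Z$.

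Now let $T=NR$, with $N$ large. On the set where $s<1$, the $\approx$-class of $y(\xi)$ is locally constant. Remove from $K_2$ the components of $\{s<1/2\}$ on which $d(x,y(\xi))=o(R)$. On what remains, $Z_T$ is $\eps$-continuous around $x$ and stays at distance $\asymp R$ from $x$. This follows from~\eqref{eq:low2} where $s\geqslant1/2$, and from~\eqref{eq:low1} elsewhere.

So $Z$ is homologous to a sum of cycles carried by components of $\{s=1/2\}$. On each of these components, $y(\xi)\approx x_i$ for some $x_i$ with $d(x,x_i)=o(R)$. There $Z_T$ is at finite distance from $\xi\mapsto\iota_{x_i,T/2}(\sum 2t_j\tau_{\sigma_j})$, the sum being taken over the $\sigma_j$ which are not filling. This defines the cycles $w_i$. A radial homotopy finally brings the scale from $T/2$ to $R$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

In this section all objects are standard, except in the proof of Lemma~\ref{lem:realize}. By Proposition~\ref{prop:main}, after composing $\phi$ with a homeomorphism and changing $\Phi$ and $\Psi$ by bounded amounts, we may assume that $S'=S$ and that \emph{$\Phi(y)$ and $\Psi(y)$ are isotopic to $y$ for all $y$}.

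\subsection{Rings}

A \emph{ring} is the intersection of a sequence of closed nonseparating annuli, each contained in the interior of the preceding one. Equivalently, it is a continuum in an open nonseparating annulus whose complement there has two components, one at each end. Its \emph{class} is the isotopy class of the annulus. Rings need not be PL, nor locally connected. A decreasing intersection of rings is a ring. So is the union of a ring and an arc which meets it only at one endpoint.

\begin{proposition}\label{prop:rings}
There is a bijection $F$ of the set of rings such that $F$ and $F^{-1}$ preserve classes, inclusion, and disjointness between rings of distinct classes. Moreover, for every nonseparating curve $a$, the ring $F(a)$ misses a curve at uniformly bounded distance from $\phi(a)$.
\end{proposition}

\begin{proposition}\label{prop:points}
Every bijection of the set of rings with the properties stated in the first sentence of Proposition~\ref{prop:rings} is induced by a homeomorphism of $S$.
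\end{proposition}

Let us see how our results follow from these two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h$ be the homeomorphism inducing $F$. Then $d^\dagger(h(a),\phi(a))$ is bounded on nonseparating PL curves, hence on all vertices.

For uniqueness, we show that a homeomorphism $h\neq\mathrm{id}$ has unbounded displacement. Choose $p$ with $p'=h^{-1}(p)\neq p$, and a curve $a$ missing both points. Let $f$ push $p$ along a filling loop, by an isotopy which fixes $p'$. Then $hf^m(a)$ is isotopic to $h(a)$ in $S\smallsetminus\{p\}$. On the other hand, $f$ is in a pseudo-Anosov class of $S\smallsetminus\{p\}$, so $f^m(a)$ goes to infinity in the curve graph of this surface. Distances in that graph bound $d^\dagger$ from below, as in~\cite{BHW}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aut}]
By the theorem, it suffices to show that the normal subgroup $N$ of automorphisms with bounded displacement is trivial. The graph $\mathcal X$ is hyperbolic, and each vertex is uniformly close to the center of an ideal triangle. So the orbits of $N$ are bounded. If an orbit contains two curves $a\neq b$, it is preserved by their stabilizers in $\Homeo(S)$. The set $a\cap b$ lies in a disk. By fragmentation, the group generated by the two stabilizers contains the point pushing maps supported outside this disk. We have just seen that some of these have unbounded orbits, a contradiction.
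\end{proof}

\subsection{Proof of Proposition~\ref{prop:rings}}

Fix a closed annular neighborhood $V_0$ of $a_0$. Fix also a lift $\ell$ of $a_0$, oriented by a generator $\gamma_0$ of its stabilizer. Orient each nonseparating class once and for all.

Let $B$ be a ring, and let $\gamma\in\Gamma$ represent its class. We consider the orientation preserving markings $y$ which send $a_0$ into this oriented class. Each has a lift $\tilde y$ conjugating $\gamma_0$ to $\gamma$. For $q\in\HH$, let $\delta_y(q)$ be the signed distance from $\tilde y^{-1}(q)$ to $\ell$, positive on the right. Let $P(B)$ be the set of those markings for which $B$ lies in the interior of $y(V_0)$.

\begin{lemma}\label{lem:sides}
There is a constant $D$ such that, for every ring $B$ and all $y,y'\in P(B)$, no point $q$ satisfies both $\delta_{\Phi(y)}(q)>D$ and $\delta_{\Phi(y')}(q)<-D$.
\end{lemma}

\begin{proof}
Suppose that $q$ is such a point. A lift $\tilde w$ of any marking $w$ determines a lift of the isotopic marking $\Phi(w)$. Let $z(\tilde w)$ be the preimage of $q$ under the latter. For $f\in G$, the element $\Phi(wf)^{-1}\Phi(w)f$ is isotopic to the identity, and its length is bounded in terms of $f$. Hence
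\begin{equation}\label{eq:pseudo}
d_{\HH}\big(z(\tilde w\tilde f),\,\tilde f^{-1}z(\tilde w)\big)\leqslant C(f),
\end{equation}
where $C(f)$ depends neither on $w$ nor on $q$. Let $t\colon\HH\to\ell\simeq\mathbb R$ be the orthogonal projection. Any lift of a homeomorphism which commutes with $\gamma_0$ changes $t$ by a bounded amount.

Choose a twist $\tau$ around $B$, supported in $y(V_0)\cap y'(V_0)$. Let $\tilde\tau$ be its lift which is the identity just to the right of the $\gamma$-invariant lift of its annulus.

\smallskip\noindent
\textbf{Claim.} \emph{If $D$ is large enough, then $t(z(\tilde\tau^m\tilde y))$ is bounded for $m\in\Z$.}
\smallskip

This implies the lemma. Indeed, the symmetric claim holds for $y'$ and for the lift of $\tau$ which is the identity on the left. That lift is $\gamma^{\pm1}\tilde\tau$, so $t(z(\tilde\tau^m\tilde y'))$ is unbounded. This contradicts~\eqref{eq:pseudo} with $\tilde f=\tilde y^{-1}\tilde y'$.

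To prove the claim, fix once and for all an element $\psi\in G$, supported outside $V_0$, whose class is pseudo-Anosov on $S\smallsetminus a_0$. Let $\lambda>1$ be its dilatation and $\tilde\psi$ its lift fixing $\ell$ pointwise. Let $\pi_\pm\colon\HH\to T_\pm$ be the projections to the completed real trees dual to its two invariant measured geodesic laminations. We choose the signs so that $\tilde\psi^{\pm1}$ acts on $T_\pm$ as a homothety of ratio $1/\lambda$, which fixes $o_\pm=\pi_\pm(\ell)$.

The map $\tilde\tau_0=\tilde y^{-1}\tilde\tau\tilde y$ commutes with $\tilde\psi$, and acts isometrically on $T_\pm$. The projections are equivariant for these maps, up to bounded errors. The components of $T_\pm\smallsetminus\{o_\pm\}$ correspond to the half-planes bounded by the leaves adjacent to $\ell$. Each of these half-planes has bounded image under $t$, and $\tilde\tau_0$ preserves each component lying on the right.

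Put $z_{m,n}=z(\tilde y\tilde\tau_0^m\tilde\psi^n)$. By~\eqref{eq:pseudo}, the sequence $\tilde\psi^{\pm n}\pi_\pm(z_{m,\pm n})$ converges to a point $\xi_m^\pm$ as $n\to+\infty$. The error is at most $C\lambda^{-n}$, where $C$ depends only on $\Phi$ and $\psi$. Also, $\xi^\pm_{m+1}=\tilde\tau_0^{-1}\xi_m^\pm$.

The two laminations together fill $S\smallsetminus a_0$, so every ray orthogonal to $\ell$ crosses one of them. By compactness of $a_0$, there is $c>0$ with the following property: any ball of given radius, far enough to the right of $\ell$, is sent by one of the $\pi_\pm$ to distance at least $c$ from $o_\pm$. Fix $n$ with $C\lambda^{-n}<c$. Since $\psi$ is isotopic to a map preserving either lamination, the point $\tilde\psi^{\pm n}\pi_\pm(z_{0,\pm n})$ is the projection of a point at uniformly bounded distance from $z_{0,0}$. So if $D$ is large enough, then for one of the signs, say $+$, the point $\xi_0^+$ lies in a component of $T_+\smallsetminus\{o_+\}$ on the right.

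All the points $\xi_m^+$ then lie in this component, at the same distance from $o_+$. Hence, for a fixed large $n$, all the points $z_{m,n}$ lie in one of our half-planes. Thus $t(z_{m,n})$ is bounded in $m$, and by~\eqref{eq:pseudo} so is $t(z_{m,0})$.
\end{proof}

We take $D$ valid for both $\Phi$ and $\Psi$, and set
\[ E_\gamma(B)=\{q\in\HH\ :\ |\delta_{\Phi(y)}(q)|\leqslant D\text{ for all }y\in P(B)\}. \]

\begin{observation}\label{obs:disjoint}
Let $B,B'$ be equal rings, or disjoint rings of distinct classes. Let $\gamma,\gamma'$ represent their classes and have distinct axes. Then $E_\gamma(B)\cap E_{\gamma'}(B')=\emptyset$.
\end{observation}

\begin{proof}
Choose $y\in P(B)$ and $y'\in P(B')$ with $y(V_0)$ and $y'(V_0)$ equal or disjoint. No complementary component of these annuli is an annulus or a pair of pants. So there is $f\in G$, supported in their complement, which is pseudo-Anosov on each component. We have $f^my\in P(B)$ and $f^my'\in P(B')$, and these two markings are at constant distance.

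If $q$ lies in both sets, then $\gamma$ and $\gamma'$ move $q$ a bounded distance in the metrics $d_{\Phi(f^my)}$. So the length of the conjugacy class of $[\gamma,\gamma']$ stays bounded under iteration of $f^{-1}$. This only happens for powers of the cores of the annuli. But $[\gamma,\gamma']$ is nontrivial and null-homologous.
\end{proof}

The sets $\{\delta_{\Phi(y)}>D\}$, $y\in P(B)$, are connected and intersect pairwise, and the same holds on the left. So, by Lemma~\ref{lem:sides}, the compact set $E_\gamma(B)/\langle\gamma\rangle$ has exactly two complementary components in the annulus $\HH/\langle\gamma\rangle$, one at each end. Hence exactly one of its components separates the ends, and this one also has two complementary components. By Observation~\ref{obs:disjoint} it embeds in $S$, together with a neighborhood. Its image is a ring, which we denote by $F(B)$.

The map $F$ preserves classes and inclusion. By Observation~\ref{obs:disjoint}, it preserves disjointness between distinct classes. It also commutes with decreasing intersections, because $P(\bigcap B_n)=\bigcup P(B_n)$. In the same way, $\Psi$ defines a map $F'$. To see that $F'$ is the inverse of $F$, we need one more lemma.

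\begin{lemma}\label{lem:realize}
There is a constant $C$ with the following property. If the $\gamma$-invariant lift of a ring $B$ lies in $\{|\delta_w|\leqslant D\}$, then $P(B)$ contains a marking within $C$ of $w$.
\end{lemma}

\begin{proof}
We argue in the ultrapower, and we may suppose that $w=\mathrm{id}$. By Observation~\ref{obs:graph}, it suffices to find an annulus around $B$ whose boundary is bounded. Thicken $B$ to an annulus $V$ whose lifts stay within $D+1$ of those of $a_0$, and let $\widetilde V$ be its full preimage.

Let $Y$ be a component of the preimage of $S\smallsetminus a_0$, let $\Gamma_0$ be its stabilizer, and fix a standard point $o\in Y$. Let $N_i$ be the $(D+1)$-neighborhoods of the half-planes complementary to $Y$. Call a set \emph{small} if it lies in one of the $N_i$. Every component of $\widetilde V$ is small.

Let $\mathbb B$ be a ball centered at $o$, transverse to $\partial\widetilde V$. The components of $\mathbb B\cap\widetilde V$ and of $\mathbb B\smallsetminus\widetilde V$ form the vertices of a tree. At a vertex contained in $N_i$, one branch of the tree contains the connected set $\mathbb B\smallsetminus N_i$, and the other branches lie in $N_i$. It follows that at most one vertex is not small.

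If the radius is a large standard number, each $N_i$ covers less than half of $\partial\mathbb B$. Then some vertex $W$ is not small. Otherwise, following the distinguished branches, we would find two adjacent vertices pointing to each other, and thus two disjoint branches each containing more than half of $\partial\mathbb B$.

Let $p\in W$, and let $\eta$ run over a standard finite generating set of $\Gamma_0$. The connected sets $\eta W$ miss $\widetilde V$ and are not small. By uniqueness in a larger ball, of finite radius, $p$ is joined to each $\eta p$ by a bounded path missing $\widetilde V$. These paths project to a bounded web in $S\smallsetminus V$ which carries $\Gamma_0$. The component containing $V$ of the complement of a thin neighborhood of this web is therefore an annulus. Its boundary is bounded, by Lemma~\ref{lem:web}.
\end{proof}

Let $p\notin B$, and let $\tilde p$ be any lift of $p$. By pushing $p$ in the complement of $B$, we find $y\in P(B)$ with $|\delta_y(\tilde p)|$ as large as we wish. Lemma~\ref{lem:realize} gives $w\in P(F(B))$ within $C$ of $\Phi(y)$. Then $\Psi(w)$ is uniformly close to $y$, so $|\delta_{\Psi(w)}(\tilde p)|>D$. This proves that $F'F(B)\subset B$.

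Equality follows when $B$ is a curve, since a curve contains no smaller ring. By monotonicity it follows for closed annuli, which are unions of curves. By taking decreasing intersections, it follows for all rings. Symmetrically, $FF'=\mathrm{id}$.

Finally, let $a$ be a nonseparating curve, and choose $y\in P(a)$ with $\dot y=a$. Let $w\in P(F(a))$ be within $C$ of $\Phi(y)$. The boundary curves of $w(V_0)$ miss $F(a)$, and are uniformly close to $\phi(a)$. \qed

\subsection{Proof of Proposition~\ref{prop:points}}

A \emph{lollipop} with tip $p$ is the union $Q$ of a nonseparating curve $a$ and of an arc, its tail, which meets $a$ only at its origin and ends at $p$. We set
\[ \Tip(Q)=F(Q)\smallsetminus\bigcup F(Q^-), \]
where $Q^-$ runs over the lollipops obtained by shortening the tail. We will show that this set is a point, and depends only on $p$.

A \emph{dumbbell} $\Delta$ consists of two disjoint curves $a,a'$ with connected complement, and of an arc $J\colon[0,1]\to S$ from $a$ to $a'$ whose interior misses both. We put $Q_s=a\cup J[0,s]$ and $Q'_s=J[s,1]\cup a'$.

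\begin{lemma}\label{lem:dumbbell}
For $0<t<1$, we have $\Tip(Q_t)=F(Q_t)\cap F(Q_t')=\Tip(Q_t')$, and this set is nonempty.
\end{lemma}

\begin{proof}
Fix $0<s<1$, and let $X=F(Q_s)\cup F(Q_s')$. Call a curve \emph{foreign} if it is nonseparating and isotopic to neither $a$ nor $a'$. The connected set $S\smallsetminus\Delta$ is a union of foreign curves.

We first show that every component $U$ of $S\smallsetminus X$ contains a foreign curve. Suppose not. If $c\subset S\smallsetminus\Delta$ is foreign, then $F(c)$ misses $X$, and its component in $S\smallsetminus X$ contains foreign curves. So $F(c)$ misses $U$. Choose two arcs $J_1,J_2$ which start at the same point of $\partial U$, and are otherwise disjoint and contained in $U$. By symmetry we may suppose that this point lies in $F(Q_s)$.

The two rings $F^{-1}(F(Q_s)\cup J_i)$ strictly contain $Q_s$. They miss all the curves $c$ above, so they lie in $\Delta$. Hence they both contain $Q_u$ for some $u>s$. This gives $F(Q_u)\subset F(Q_s)$, which is absurd.

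Thus $S\smallsetminus X$ is a union of foreign curves $b$. For each of them $F^{-1}(b)$ misses $\Delta$, so $b$ misses $F(Q_t)$. We conclude that
\[ F(Q_t)\subset F(Q_s)\cup F(Q_s')\qquad\text{for all }0<s<1. \]
Therefore $\Tip(Q_t)$ lies in $\bigcap_{s<t}F(Q'_s)$. This intersection equals $F(Q'_t)$, since $F$ is an isomorphism of ordered sets. Conversely, $F(Q'_t)$ misses $F(Q_s)$ for all $s<t$. This proves the first equality, and the second is symmetric. The set is nonempty because $Q_t$ meets $Q_t'$.
\end{proof}

\begin{lemma}\label{lem:tip}
The set $\Tip(Q)$ depends only on the tip $p$ of $Q$.
\end{lemma}

\begin{proof}
Consider first two lollipops with the same curve $a$, whose tails meet only at $p$. Every complementary component of their union is adjacent to $p$. Together these components carry a subgroup of $H_1(S)$ of rank at least $2g-2\geqslant2$. So one of them contains a curve $a'$ such that $a\cup a'$ does not separate. Joining $a'$ to $p$ in this component, we get a lollipop which forms a dumbbell with each of the first two, and Lemma~\ref{lem:dumbbell} applies.

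By the usual surgery of arcs, as in~\cite[Section~3.4]{LRW}, any two tails from $a$ to $p$ are connected by a sequence of tails in which consecutive terms meet only at $p$. So $\Tip(Q)$ depends only on $a$ and $p$.

By Lemma~\ref{lem:dumbbell} again, it does not change if we replace $a$ by a disjoint curve $a'\not\ni p$ such that $a\cup a'$ does not separate. These moves connect all the nonseparating isotopy classes of $S\smallsetminus\{p\}$, since $g\geqslant2$~\cite[Theorem~1.1]{Har1}. They also connect isotopic curves, because nearby curves have a common neighbor and isotopies are compact.
\end{proof}

We may now write $\Tip(p)$ for this set. If a ring $B$ misses $p$, then it misses some lollipop of another class with tip $p$. So $F(B)$ misses $\Tip(p)$. Any two distinct points lie on disjoint nonseparating curves of distinct classes, and the preimages of these curves under $F$ cannot both contain $p$. Hence $\Tip(p)$ is a single point $h(p)$, and
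\[ h(p)\in F(B)\ \Longrightarrow\ p\in B. \]

In the same way, $F^{-1}$ defines a map $h'$ such that $h'(q)\in B$ implies $q\in F(B)$. So every ring containing $h'h(p)$ contains $p$, which forces $h'h(p)=p$. Symmetrically, $hh'=\mathrm{id}$. Thus $h$ is a bijection, and $h(B)=F(B)$ for every ring $B$.

Finally, a closed set missing a point $p$ is covered by finitely many closed nonseparating annuli missing $p$. So the complements of rings generate the topology of $S$, and $h$ is a homeomorphism. \qed

\end{document}
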